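\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}

\begin{document}
\title{\bf Noise Restores Unique Continuation for Parabolic Equations with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Unique continuation and backward uniqueness can fail for uniformly parabolic equations with H\"older coefficients. We prove that a nondegenerate multiplicative noise, however small, restores both properties, in every dimension and for coefficients that are only bounded and measurable in time and space. The results hold from sets of positive measure, and on one event of probability one for all solutions, adapted or not. They include an interpolation inequality at one time and an observability estimate. Space-time white noise in dimension one is allowed, so the flow of the KPZ equation on the circle is almost surely injective. In place of a Carleman estimate, the proof compares the metric entropy of the set of solutions with a small ball probability.
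\end{abstract}

\bigskip
\noindent{\bf 2020 Mathematics Subject Classification}. Primary: 60H15; Secondary: 35B60, 60H50, 93B07.

\bigskip
\noindent{\bf Key Words}. Unique continuation, backward uniqueness, stochastic parabolic equations, measurable coefficients, regularization by noise, KPZ equation.

\section{Introduction and main results}

Fix $T>0$ and $n\ge1$. Let $G$ be a bounded Lipschitz domain in $\R^n$ or the torus $\TT^n=\R^n/\ZZ^n$, and let $Q=(0,T)\times G$. We write $d_G(x)=\min\{1/4,\operatorname{dist}(x,\partial G)\}$. On the torus, $d_G=1/4$ and $|x-y|$ is the geodesic distance. The norm of $L^2(G)$ is $\|\cdot\|$, and $|E|$ is the Lebesgue measure of a set $E$. The coefficients $a^{ij},b,c_k\in L^\infty(Q)$ and $a\in L^\infty(Q;\R^n)$ are real and deterministic, and for some $a_0>0$,
\[
\sum_{i,j}a^{ij}(t,x)\xi^i\xi^j\ge a_0|\xi|^2,\qquad (t,x)\in Q,\ \xi\in\R^n.
\]
No continuity is required of any of them.

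Let $w=(w_k)$ be a finite or infinite sequence of independent standard Brownian motions on a complete filtered probability space $(\Omega,\mathcal F,\{\mathcal F_t\},\PP)$. We study the It\^o equation
\begin{equation}\label{eq}
dz-\sum_{i,j}(a^{ij}z_{x_i})_{x_j}dt=[\langle a,\nabla z\rangle+bz]\,dt+z\sum_kc_k\,dw_k(t)\qquad\text{in }Q,
\end{equation}
under two standing assumptions on the noise.

\begin{itemize}
\item[(H1)] There are $C>0$ and $q\in[1,2]$ with $\beta:=n(1-1/q)<1$ such that, for a.e.\ $t$,
\[
\sum_k\Big(\int_Gc_k(t,x)f(x)\,dx\Big)^2\le C\|f\|_{L^q(G)}^2,\qquad f\in L^q(G).
\]
\item[(H2)] There is $\gamma>0$ such that, for every cylinder $\cC=(t,t+\rho^2)\times B(x,\rho)\subset Q$ with $\rho\le d_G(x)$, one can find $h\in L^2(0,T;\ell^2)$ of norm at most $1$ for which the weakly convergent sum $\phi=\sum_kh_kc_k$ satisfies
\[
0\le\phi\le \mathbf 1_{\cC},\qquad \int_Q\phi\,dxdt\ge\rho^\gamma .
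\]
\end{itemize}

Condition (H1) makes the equation well posed. It holds with $q=1$ if $\sum_kc_k^2$ is bounded. Condition (H2) says that the noise acts at each small scale with at least polynomial strength. Both hold for space-time white noise when $n=1$. In every dimension they also hold for noises of arbitrarily small amplitude and any prescribed finite smoothness in $x$, and one Brownian motion can be enough (Remark \ref{examples}).

With the zero Dirichlet condition, or on the torus, \eqref{eq} has a random Green function $Z(t,x;s,y)$ which is continuous for $s<t$ (Lemma \ref{green}). The mild solution with value $f$ at time $s$ is
\[
S(t,s)f(x)=\int_GZ(t,x;s,y)f(y)\,dy .
\]
Outside one null set, this formula defines the solutions for all $s$ and all $f\in L^2(G)$. For local solutions we use the following notion. It involves neither boundary conditions nor adaptedness, and asks only that the influence of distant data be exponentially small over short times.

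\begin{definition}\label{pathwise}
Fix $\omega$ and a subdomain $G_1\subseteq G$. A measurable function $z$ is a {\it pathwise solution} in $(0,T)\times G_1$ if each point of this set has a neighborhood $I\times B$ with the following properties. The set $I\subset(0,T)$ is an interval, $B$ is a ball of radius at most $1/8$ whose double $2B$ has closure in $G_1$, $z\in L^\infty(I;L^2(2B))$, and for some $\mu>0$,
\begin{equation}\label{local}
\iint_{\{s,t\in I,\ s<t\}}e^{\mu/(t-s)}\big\|z(t)-S(t,s)(\mathbf 1_{2B}z(s))\big\|_{L^2(B)}^2\,dsdt<\infty .
\end{equation}
\end{definition}

Solutions in the usual senses have this property almost surely (Lemma \ref{usual}). Here are the two main results.

\begin{theorem}\label{T1}
With probability one, every pathwise solution $z$ of \eqref{eq} in a cylinder $(0,T)\times G_1$ has the following property: for a.e.\ $t$, either $z(t,\cdot)=0$ a.e.\ in $G_1$ or $z(t,\cdot)\neq0$ a.e.\ in $G_1$. In particular, if $z=0$ in $(0,T)\times E$ for some $E\subset G_1$ with $|E|>0$, then $z=0$ in $(0,T)\times G_1$.
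\end{theorem}

\begin{theorem}\label{T2}
With probability one, the following statements hold for all $0\le s<t\le T$ and all $f\in L^2(G)$, where $z=S(\cdot,s)f$.
\begin{itemize}
\item[\rm(i)] If $z(t,\cdot)$ vanishes on a subset of $G$ of positive measure, then $f=0$. In particular, $S(t,s)$ is injective.
\item[\rm(ii)] For every $E\subset G$ with $|E|>0$ there is $C=C(\omega,E)$ such that
\begin{equation}\label{interp}
\|z(t)\|\le e^{C/(t-s)^2}\,\|z(t)\|_{L^1(E)}^{1/4}\,\|f\|^{3/4},
\end{equation}
and, when $s=0$,
\begin{equation}\label{obs}
\|z(T)\|\le C\int_0^T\!\!\int_E|z|\,dxdt.
\end{equation}
\item[\rm(iii)] If $f\ne0$ and $x_0\in G$, there is $C$ such that $\sup_{B(x_0,r)}|z(t,\cdot)|\ge e^{-C|\log r|^4}$ for all small $r$.
\end{itemize}
\end{theorem}

Take $G=\TT$, $a^{11}=1/2$, $a=b=0$ and space-time white noise. For a continuous function $H_0$, the solution $S(t,0)e^{H_0}$ is positive \cite{Mu}, and its logarithm $H(t)$ is the Cole--Hopf solution of the KPZ equation \cite{BG}. Theorem \ref{T2}(i), applied to $e^{H_0}-e^{\lambda+\widetilde H_0}$, gives the following.

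\begin{corollary}
With probability one, if two solutions $H,\widetilde H$ of the KPZ equation on $\TT$, with the same noise and continuous initial data, differ by a constant $\lambda$ on a set of positive measure at some time $t>0$, then $H_0-\widetilde H_0\equiv\lambda$.
\end{corollary}

The study of unique continuation for stochastic parabolic equations began with X.~Zhang \cite{Z}. He treated adapted solutions that vanish almost surely on an open cylinder, with one Brownian motion, $a^{ij}\in W^{1,\infty}(0,T;W^{2,\infty}_{loc}(G))$ and a noise coefficient that is Lipschitz in $x$. Observability in mean square is due to Tang and Zhang \cite{TZ}. For the Laplacian, L\"u and Yin \cite{LY} obtained continuation from one time and, in convex domains, a mean square inequality of the type \eqref{interp}; see \cite{FZ,LYZZ} for the whole space. Liao and L\"u \cite{LL1} proved strong unique continuation for $a^{ij}\in C^{1,2}$, and Barbu and R\"ockner \cite{BR} proved backward uniqueness results. These works need regular leading coefficients and a noise that is a function of $x$. They show that a deterministic property survives the noise.

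In our setting the deterministic property is false. Following Pli\'s \cite{P}, Miller \cite{Mi} constructed divergence form equations with H\"older coefficients that have nontrivial solutions vanishing on a half-space ($n=3$) or after a finite time ($n=2$). Filonov \cite{Fi} even found a compactly supported eigenfunction. Multiplied by $e^{w_1(t)-t/2}$, these examples solve \eqref{eq} with the single noise coefficient $c_1=1$. So (H2) cannot be omitted from either theorem, and it is the noise that produces uniqueness. Restoration of uniqueness by noise is known for the Cauchy problem for transport equations \cite{FGP}. The closest result on unique continuation is that of Liao and L\"u \cite{LL2}, who showed that noise restores continuation across characteristic surfaces for adapted solutions of wave equations. We know of no earlier result of this kind for parabolic equations, nor of a unique continuation theorem for sign-changing solutions with multiplicative space-time white noise.

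Carleman estimates and frequency functions require derivatives of the $a^{ij}$, so we argue by counting. At precision $e^{-K}$, the solutions that have run for a time $\tau$ form a set of dimension about $(K/\tau)^{n/2}$. Now follow one solution along a chain of at most $K/(C\log K)$ short parabolic steps. If its modulus falls from $e^{-K}$ to $e^{-2K}$, then cancellations have occurred whose probability is exponentially small in $K$. These costs multiply over well separated chains. When the number of chains is much larger than the dimension, no solution can fall along all of them, even one chosen with knowledge of the whole noise path. The factor $\log K$ is the price of a polynomially weak noise. We can just afford it, because $\sum_j1/\log K_j$ diverges for a geometric sequence $K_j$.

The pairing of a net with a small ball bound is borrowed from the theory of random matrices \cite{LPRT} and from prevalence arguments \cite{HK}. The dimension bound uses contraction of volumes, as in the theory of attractors \cite{Te}. The choice of a thin level set in Section \ref{S4} follows De Giorgi's classical pigeonhole argument, and \eqref{obs} is derived from \eqref{interp} by the telescoping method of \cite{LM,PW}.

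\begin{remark}\label{examples}
Let $(e_k)$ be the real trigonometric basis of $\TT^n$, or of a cube containing $G$, and let $-\Delta e_k=\lambda_ke_k$. Put $c_k=\sigma(1+\lambda_k)^{-\nu/2}e_k$, where $\sigma\ne0$, $\nu\ge0$ and $\nu>n/2-1$. Then (H1) is the Sobolev embedding $L^q\subset H^{-\nu}$. For (H2), take $\phi=\rho^A\mathbf 1_{(t,t+\rho^2)}\psi((\cdot-x)/\rho)$, with a smooth bump $\psi$ and $A$ large. Space-time white noise is the case $n=1$, $\nu=0$.

Here is an example with one Brownian motion. Let $\psi_{j,l}$, $1\le l\le l_j=O(2^{jn})$, be the translates of $\psi(2^jx)$ centered at the points of $2^{-j}\ZZ^n\cap G$. Choose disjoint blocks of binary digits of $t$, the $j$-th of length $Aj$ and lying beyond the digit $2j$. Let $E_{j,l}$ be the set of $t$ for which block $j$ spells the integer $l$ and no block $j'>j$ spells an integer in $[1,l_{j'}]$. These sets are disjoint. For large $A$, the set $E_{j,l}$ fills a fraction at least $2^{-Aj-1}$ of each dyadic interval $I$ of length $4^{-j}$. For an integer $\nu$, the function $c_1=\sum_{j,l}2^{-\nu j}\mathbf 1_{E_{j,l}}(t)\psi_{j,l}(x)$ lies in $L^\infty(0,T;C^\nu(\overline G))$ and satisfies (H2), with $h=\mathbf 1_{E_{j,l}\cap I}$.
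\end{remark}

\begin{remark}
By conditioning, the coefficients may be random and independent of $w$. Our theorems do not cover general adapted coefficients or degenerate noise, both of which are allowed in \cite{Z}. We prove no moment bounds for $C(\omega,E)$, and the bound in Theorem \ref{T2}(iii) is weaker than vanishing of finite order.
\end{remark}

Section \ref{S2} constructs the Green function. Section \ref{S3} contains the key estimate, Theorem \ref{key}. Theorems \ref{T1} and \ref{T2} are deduced from it in Sections \ref{S4} and \ref{S5} by deterministic arguments.

\section{The Green function of stochastic parabolic operators}\label{S2}

We write $X=(t,x)$, $Y=(s,y)$ and $|X-X'|=|t-t'|^{1/2}+|x-x'|$. Kernels are zero for $t\le s$, and kernels and the solutions $S(\cdot,s)f$ are extended by zero outside $G$. Put $\kappa=(1-\beta)/2>0$. Let $\Gamma(X;Y)$ be the Dirichlet (or periodic) Green function of \eqref{eq} without noise. We need the following classical facts.

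\begin{lemma}[\cite{A}, {\cite[Chapter III]{LSU}}]\label{aronson}
There are $C,\nu>0$ and $\alpha\in(0,\kappa/2)$ with the following properties. Let $g$ be the heat kernel of $\partial_t-\nu\Delta$ on $\R^n$ (or $\TT^n$), and let $g_\mu=(t-s)^\mu g$. Then $0\le\Gamma\le Cg$, and
\begin{equation}\label{nash}
|\Gamma(X;Y)-\Gamma(X';Y')|\le C\big(|X-X'|+|Y-Y'|\big)^{4\alpha}\big[g_{-2\alpha}(X;Y)+g_{-2\alpha}(X';Y')\big].
\end{equation}
Moreover, $\Gamma(X;Y)\ge C^{-1}(t-s)^{-n/2}$ if $|x-y|\le2\sqrt{t-s}$ and $d_G(y)\ge4\sqrt{t-s}>0$.
\end{lemma}

When the increment is small compared with $\sqrt{t-s}$ or $\sqrt{t'-s'}$, \eqref{nash} is the H\"older estimate up to the boundary for the equation and its adjoint. Otherwise it follows from $\Gamma\le Cg$.

\begin{definition}
Let $\Lambda\ge1$. A kernel $Z$ is {\it $\Lambda$-regular} if it is continuous for $0\le s<t\le T$, its integral operators satisfy $S(t,r)S(r,s)=S(t,s)$ for $s<r<t$, and
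\begin{itemize}
\item[(Z1)] $|Z(X;Y)|\le\Lambda(t-s)^{-n/2}e^{-|x-y|^2/(\Lambda(t-s))}$;
\item[(Z2)] $|Z(X;Y)-Z(X';Y)|\le\Lambda(t-s)^{-(n+\alpha)/2}|X-X'|^\alpha$ for $s<t\le t'$;
\item[(Z3)] $Z(X;Y)\ge\Lambda^{-1}(t-s)^{-n/2}$ if $0<t-s\le1/\Lambda$, $|x-y|\le2\sqrt{t-s}$ and $d_G(y)\ge4\sqrt{t-s}$.
\end{itemize}
\end{definition}

By (Z1), the operators $S(t,s)$ are uniformly bounded on $L^2(G)$ and on $L^\infty(G)$, and
\begin{equation}\label{HS}
\|S(t,s)\|_{L^2\to L^\infty}+\|S(t,s)\|_{\rm HS}\le C(t-s)^{-n/4},
\end{equation}
where HS denotes the Hilbert--Schmidt norm. For $\phi\in L^\infty(Q)$ put
\[
(Z_1\phi Z_2)(X;Y)=\int_QZ_1(X;U)\phi(U)Z_2(U;Y)\,dU,\qquad Z^\phi=Z+Z\phi Z+Z\phi Z\phi Z+\cdots.
\]
If $Z$ is regular, the term of order $j$ in $\phi$ is continuous for $s<t$ and is bounded by $(C\|\phi\|_{L^\infty})^j/j!$ times a fixed Gaussian kernel. So the series converges, and termwise subtraction gives Duhamel's formula
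\begin{equation}\label{duhamel}
Z^{\phi'}-Z^\phi=Z^{\phi'}(\phi'-\phi)Z^\phi .
\end{equation}

For an adapted random field $\Phi$, set
\[
\cI\Phi(X)=\sum_k\int_0^t\!\!\int_G\Gamma(X;r,v)\Phi(r,v)c_k(r,v)\,dv\,dw_k(r).
\]
The next lemma uses the usual chaos expansion; see \cite{AJRS} for the Laplacian with white noise.

\begin{lemma}\label{green}
The equation $Z(\cdot\,;Y)=\Gamma(\cdot\,;Y)+\cI Z(\cdot\,;Y)$ has a solution $Z=Z[w]$, a Borel function of the path $w$, with the following properties.
\begin{itemize}
\item[\rm(i)] Almost surely, $Z$ is $\Lambda$-regular for some integer $\Lambda(\omega)$, and $S(t,s)f\to f$ in $L^2(G)$ as $t\downarrow s$, for all $s$ and $f$.
\item[\rm(ii)] If $h\in L^2(0,T;\ell^2)$ and $\phi=\sum_kh_kc_k$ is bounded, then $Z[w+\int_0^\cdot h]=Z[w]^\phi$ almost surely.
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1.} Let $\|\cdot\|_p$ be the norm of $L^p(\Omega)$, $p\ge2$. By the Burkholder--Davis--Gundy inequality, (H1) and Minkowski's inequality, an adapted field $\Psi$ satisfies
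\begin{equation}\label{BDG}
\Big\|\sum_k\int_0^T\!\!\int_G\Psi c_k\,dv\,dw_k(r)\Big\|_p^2\le C_p\int_0^T\big\|\,\|\Psi(r,\cdot)\|_p\big\|_{L^q(G)}^2dr.
\end{equation}
The function $g(X;r,\cdot)g(r,\cdot\,;Y)/g(X;Y)$ is the density of a Brownian bridge at time $r$. Hence
\begin{equation}\label{bridge}
\|g(X;r,\cdot)g(r,\cdot\,;Y)\|_{L^q}^2\le Cg(X;Y)^2\Big(\frac{(t-r)(r-s)}{t-s}\Big)^{-\beta}.
\end{equation}
Let ${\rm B}$ be the Beta function. For $\mu>-\kappa$ these two bounds give
\begin{equation}\label{iter}
\|\Phi\|_p\le g_\mu(\cdot\,;Y)\quad\Longrightarrow\quad\|\cI\Phi\|_p\le C_p\,{\rm B}(2\mu+2\kappa,2\kappa)^{1/2}g_{\mu+\kappa}(\cdot\,;Y).
\end{equation}
The Beta factor tends to $0$ as $\mu\to\infty$. Thus $Z=\sum_{j\ge0}\cI^j\Gamma$ converges, it is the only solution with $\|Z\|_2\le Cg$, and
\begin{equation}\label{small}
\|Z-\Gamma\|_p\le C_p\,g_\kappa .
\end{equation}
The bound \eqref{nash} also holds for $\|Z(X;Y)-Z(X';Y')\|_p$. For an increment in $Y$, apply the series to $\Gamma(\cdot\,;Y)-\Gamma(\cdot\,;Y')$, and note that \eqref{iter} extends to a sum of two majorants by the triangle inequality. For an increment in $X$, insert \eqref{nash} into $\Gamma+\cI Z$, and use \eqref{BDG}, \eqref{bridge} and $4\alpha+\beta<1$.

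{\it Step 2.} For each dyadic $\delta$, cover the set where $\delta^2\le t-s\le4\delta^2$ and $x,y\in\overline G$ by $O(\delta^{-2n-4})$ overlapping parabolic cubes of side $\delta/10$. On one such cube let $R=Z-\Gamma$, and let $m$ be the value of $\delta^{-n}e^{-|x-y|^2/(C\delta^2)}$ at its center. Then $\|R\|_p\le C_pm\delta^{2\kappa}$. The geometric mean of \eqref{small} and the increment bound shows that an increment of $R$ over a distance $\Delta$ has norm at most $C_pm\delta^\kappa(\Delta/\delta)^{2\alpha}$.

Rescale the cube to unit size. By Kolmogorov's theorem, for large $p$, the parabolic $C^\alpha$ norm of $R$ exceeds $m\delta^{\kappa/2}$ with probability at most $C_p\delta^{\kappa p/2}$. By the Borel--Cantelli lemma, this norm is at most $C(\omega)m\delta^{\kappa/2}$ on all cubes. Together with Lemma \ref{aronson}, this proves (Z1)--(Z3). It also shows that the operator with kernel $R$ has norm $O((t-s)^{\kappa/4})$ on $L^2(G)$, which gives $S(t,s)f\to f$.

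Fix $Y$ and $r>s$. The field equal to $Z(X;Y)$ for $t\le r$ and to $\int_GZ(X;r,v)Z(r,v;Y)\,dv$ for $t>r$ solves the same equation as $Z(\cdot\,;Y)$. Uniqueness and continuity give the composition law, and (i) is proved.

{\it Step 3.} Let $\widetilde Z=Z[w+\int_0^\cdot h]$. By the Cameron--Martin theorem, $\widetilde Z$ is almost surely regular, $\|\widetilde Z\|_p\le C_pg$, and $\widetilde Z=\Gamma+\Gamma\phi\widetilde Z+\cI\widetilde Z$. Put $Z'=Z+Z\phi\widetilde Z$. Since $\widetilde Z(r,v;Y)$ is $\mathcal F_r$-measurable, the stochastic Fubini theorem gives $Z'=\Gamma+\Gamma\phi\widetilde Z+\cI Z'$. So $Z'-\widetilde Z=\cI(Z'-\widetilde Z)$, and $Z'=\widetilde Z$ by \eqref{iter}. By continuity, the identity $\widetilde Z=Z+Z\phi\widetilde Z$ holds almost surely at all points. Iterating it gives (ii).
\end{proof}

\begin{lemma}\label{usual}
The following are pathwise solutions in $(0,T)\times G_1$.
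\begin{itemize}
\item[\rm(i)] Whenever $Z$ is regular, all functions $z(t)=S(t,0)f+\int_0^tS(t,r)F(r)\,dr$ with $f\in L^2(G)$, $F\in L^2(Q)$ and $F=0$ in $(0,T)\times G_1$.
\item[\rm(ii)] If $\sum_kc_k^2\in L^\infty(Q)$, almost all paths of any adapted weak solution of \eqref{eq} in the class $L^2(\Omega;C([0,T];L^2_{loc}(G_1)))\cap L^2(\Omega\times(0,T);H^1_{loc}(G_1))$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ have radius $r_0$, and let $v(t)=z(t)-S(t,s)(\mathbf 1_{2B}z(s))$. In case (i), $v$ is generated by data and sources supported outside $2B$, so \eqref{local} follows from (Z1).

In case (ii), mild and variational solutions coincide. So for fixed $s$ the process $v$ solves \eqref{eq} in $(s,T)\times2B$, with $v(s)=0$. Take $\chi\in C_c^\infty(2B)$ equal to $1$ on $\frac32B$, and put $\theta=\chi e^{-\lambda\operatorname{dist}(\cdot,B)}$. Then $|\nabla\theta|^2\le2\lambda^2\theta^2+Ce^{-\lambda r_0}$. It\^o's formula and ellipticity give
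\[
\frac d{dt}\EE\int\theta^2v^2dx\le C\,\EE\int(\theta^2+|\nabla\theta|^2)v^2dx.
\]
By Gronwall's inequality, $\EE\|v(t)\|_{L^2(B)}^2\le Ce^{C\lambda^2(t-s)-\lambda r_0}$, with $C$ independent of $s,t,\lambda$. Optimizing in $\lambda$, we see that the integral in \eqref{local} has finite expectation for small $\mu$. It remains to cover $G_1$ by countably many balls.
\end{proof}

\section{A small ball estimate for stochastic parabolic operators}\label{S3}

In this section $C$ depends only on $\Lambda,\alpha,\gamma,T$ and $G$. We first describe the chains along which solutions will be followed.

\begin{definition}
Let $1/\eps$, $D$ and $N$ be positive integers. An {\it $(\eps,D)$-bundle} with $N$ steps consists of times $t_0<\dots<t_N\le T$ and finitely many {\it chains} $(t_k,x_{i,k})_{0\le k\le N}$, with $x_{i,k}\in G$, such that the widths $r_k=\sqrt{t_{k+1}-t_k}$ satisfy
\begin{equation}\label{bundle}
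r_k\ge\eps,\quad|x_{i,k+1}-x_{i,k}|\le r_k,\quad d_G(x_{i,k})\ge Dr_k,\quad|x_{i,k}-x_{j,k}|\ge Dr_k\ \ (i\ne j)
\end{equation}
for $0\le k<N$. We call $(t_0,x_{i,0})$ an {\it initial point} and $(t_N,x_{i,N})$ an {\it end point}.

An {\it $(\eps,D)$-system} with $N$ steps is a finite family of such bundles, whose time intervals $[t_0,t_N]$ are at distance at least $\eps^2$ from each other, and whose end points all lie in one translate of the lattice $\eps^2\ZZ\times\eps\ZZ^n$.
\end{definition}

The lattice condition prevents the end points from being placed one by one on the zero set of a solution.

\begin{theorem}\label{key}
For almost every $\omega$ there are integers $D$ and $K_0$ with the following property. Let $K\ge K_0$ and $1/\eps\ge K$ be integers, and let $s\ge0$ and $\tau\ge8\eps^2$. Consider an $(\eps,D)$-system in $[s+\tau,T]\times G$ with $N$ steps and $m$ chains in total, where
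\begin{equation}\label{sizes}
N\le\frac K{D\log(1/\eps)},\qquad m\ge D\Big(\frac K\tau\Big)^{n/2}.
\end{equation}
Then no solution $u=S(\cdot,s)f$ with $\|f\|\le1$ satisfies
\begin{equation}\label{drop}
|u|\ge e^{-K}\text{ at all initial points},\qquad|u|\le e^{-2K}\text{ at all end points}.
\end{equation}
\end{theorem}

A multiplicative noise acts only where the solution is not small. The next lemma replaces a point value by a cylinder on which the solution keeps its sign and size.

\begin{lemma}\label{select}
Let $Z$ be $\Lambda$-regular, let $K$ be large in terms of $\Lambda$, let $1/\eps\ge K$ be an integer, and put $\rho=\eps^{n+6}$. Let $s+\eps^2\le t\le T-\eps^2$, and suppose that $u=S(\cdot,s)f$ satisfies $|u|\le e^K$ on $[t-\eps^6,t]\times G$. Given at most $\eps^{-n-1}$ points $x_i\in G$, there are a time $t'\in[t-\eps^6,t]\cap\rho^2\ZZ$ and points $y_i\in\rho\ZZ^n$ with $|y_i-x_i|\le4\eps^2$, such that each $\zeta_i=u(t',y_i)$ satisfies at least one of the following:
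\begin{itemize}
\item[\rm(a)] $|\zeta_i|\le3e^{-2K}$;
\item[\rm(b)] $|\zeta_i|\ge e^{-3K}$, and $u/\zeta_i\ge1/2$ on $[t',t'+\rho^2]\times B(y_i,\rho)$.
\end{itemize}
If $|u(t,x_i)|\ge e^{-K}$, then {\rm(b)} holds and $|\zeta_i|\ge e^{-K}/C$.
\end{lemma}

\begin{proof}
Put $\lambda=\eps^3$, $\sigma=\eps^{n+5}$ and
\[
F_i(r)=\max\Big\{e^{-2K},\ \max_ye^{-|y-x_i|/\lambda}|u(r,y)|\Big\},\qquad t-\lambda^2\le r\le t.
\]
By (Z1), there is $C_0\ge1$ with $\int|Z(r',x;r,y)|e^{|x-y|/\lambda}dy\le C_0$ for $0<r'-r\le\lambda^2$. Hence $F_i(r')\le C_0F_i(r)$ for $r\le r'$.

At least $\eps^{-2n-4}-1$ intervals $[(l-1)\sigma^2,l\sigma^2]$, $l\in\ZZ$, lie in $[t-\lambda^2,t]$. Call one of them bad for $i$ if $F_i((l-1)\sigma^2)>eC_0F_i(l\sigma^2)$. If $\nu\ge1$ intervals are bad for $i$, then $e^{-2K}\le e^K(eC_0)^{-\nu}C_0^{\nu-1}$, so $\nu\le3K$. Since $3K\eps^{-n-1}<\eps^{-2n-4}-1$, some interval $[t'-\sigma^2,t']$ is bad for no $i$.

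If $F_i(t')=e^{-2K}$, then (a) holds at a point of $\rho\ZZ^n$ nearest to $x_i$. Otherwise let $y$ realize the maximum in $F_i(t')$. Then $|y-x_i|\le3K\lambda\le3\eps^2$, and
\[
|u(t'-\sigma^2,v)|\le eC_0F_i(t')e^{|v-x_i|/\lambda}\le eC_0|u(t',y)|e^{|v-y|/\lambda}\qquad\text{for all }v.
\]
Let $y_i\in\rho\ZZ^n$ be nearest to $y$, and let $X\in[t',t'+\rho^2]\times B(y_i,\rho)$. The geometric mean of (Z1) and (Z2) gives
\[
|Z(X;t'-\sigma^2,v)-Z(t',y;t'-\sigma^2,v)|\le C(\rho/\sigma)^{\alpha/2}\sigma^{-n}e^{-|v-y|^2/(C\sigma^2)}.
\]
As $\sigma\le\lambda$, it follows that $|u(X)/u(t',y)-1|\le C\eps^{\alpha/2}\le1/3$. This proves (b), with $|\zeta_i|\ge\frac23F_i(t')$. Finally, $|u(t,x_i)|\ge e^{-K}$ implies $F_i(t')\ge e^{-K}/C_0>e^{-2K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
By Lemma \ref{green}, we may fix an integer $\Lambda$ and work on the event that $Z$ is $\Lambda$-regular. We take $D=D(\Lambda)$ large and then $K$ large. The constants $C$ do not depend on $D$. Since $N\ge1$, \eqref{sizes} gives
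\begin{equation}\label{room}
K\le\eps^{-1}\le\eps^{-N}\le e^{K/D},\qquad m\ge D.
\end{equation}

{\it Step 1. Reduction to finitely many events.} Suppose that \eqref{drop} holds for some system and some $u$. Choose $s_0,s_1\in\eps^2\ZZ$ with
\[
s\le s_0,\qquad s_1\le s+\tau-\eps^2,\qquad s_1-s_0\ge\tau/2 .
\]
Then $u=S(\cdot,s_0)f_0$ with $\|f_0\|\le C$. By (Z1) and (Z2), both $|u|$ and the $\alpha$-H\"older constant of $u$ are at most $\eps^{-C}\le e^K$ on $[s_1,T]\times G$.

Number the chains of the system by $i=1,\dots,m$. Each bundle has at most $C\eps^{-n}$ chains. For each bundle and each $k<N$, apply Lemma \ref{select} at the time $t_k$ to the points $x_{i,k}$. We obtain points $X_{i,k}=(t_k',y_{i,k})$ and disjoint cylinders
\[
\cC_{i,k}=(t_k',t_k'+\rho^2)\times B(y_{i,k},\rho)\subset Q.
\]
The end points lie in $X_*+(\eps^2\ZZ\times\eps\ZZ^n)$ for some $X_*\in[0,1]^{n+1}$. Round each coordinate of $X_*$ down to a multiple of $e^{-10K/\alpha}$, and let $X_{i,N}$ be the end points shifted accordingly. The H\"older bound gives $|u(X_{i,N})|\le3e^{-2K}$.

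Let $N_i$ be the first $k<N$ at which alternative (b) fails for chain $i$, and let $N_i=N$ if there is no such $k$. Then $N_i\ge1$, and for every $i$,
\begin{equation}\label{pat}
\begin{gathered}
|u(X_{i,0})|\ge e^{-K}/C,\qquad|u(X_{i,N_i})|\le3e^{-2K},\\
e^{-3K}\le|u(X_{i,k})|\le e^K\quad\text{and}\quad u/u(X_{i,k})\ge1/2\ \text{ on }\cC_{i,k}\qquad(0\le k<N_i).
\end{gathered}
\end{equation}

Call the list of $\eps,s_0,s_1$ and the points $X_{i,k}$, $0\le k\le N_i$, a {\it pattern}. For given $K$ and $m$, consider the deterministic set of all patterns that arise in this way from some $\Lambda$-regular kernel. There are at most $e^{CK}$ choices for $\eps,s_0,s_1$ and the rounded $X_*$. After that, each point has at most $\eps^{-C}$ possible positions. By \eqref{sizes} and \eqref{room},
\begin{equation}\label{count}
\text{the number of patterns is at most }e^{CKm/D}.
\end{equation}

Fix a pattern. Let $\mathcal E$ be the set of paths $w$ for which $Z[w]$ is $\Lambda$-regular and \eqref{pat} holds for some $u=S(\cdot,s_0)f_0$ with $\|f_0\|\le C$. By weak compactness of the ball, this is a closed condition on the kernel, so $\mathcal E$ is a Borel set. We shall estimate $\PP(w\in\mathcal E)$.

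\smallskip
{\it Step 2. Reduction to finitely many Gaussian variables.} Let $\mathcal J=\{(i,k):0\le k<N_i\}$, and let $h_{i,k},\phi_{i,k}$ be given by (H2) for $\cC_{i,k}$. For $\eta\in\R^{\mathcal J}$ put $h_\eta=\sum\eta_{i,k}h_{i,k}$ and $\phi_\eta=\sum\eta_{i,k}\phi_{i,k}$.

The $h_{i,k}$ are linearly independent, because the $\phi_{i,k}$ have disjoint supports. We can therefore write $w=w^\perp+\int_0^\cdot h_\xi$, where $\xi$ is a centered Gaussian vector, independent of $w^\perp$, whose covariance is the inverse of the Gram matrix of the $h_{i,k}$. By Hadamard's inequality the Gram determinant is at most $1$, so the density of $\xi$ is at most $1$. Since Lebesgue measure is translation invariant,
\begin{equation}\label{fibre}
\PP(w\in\mathcal E)\le\EE\,\Big|\Big\{\eta\in\R^{\mathcal J}:\ w+\int_0^\cdot h_\eta\in\mathcal E\Big\}\Big|.
\end{equation}
By Lemma \ref{green} and Fubini's theorem, for almost every $w$ the kernel $Z[w]$ is regular and $Z[w+\int_0^\cdot h_\eta]$ equals $Z^\eta:=Z[w]^{\phi_\eta}$ for a.e.\ $\eta$. Fix such a $w$, and let $S^\eta$ be the operators with kernel $Z^\eta$. We may assume that some $Z^\eta$ is $\Lambda$-regular, since otherwise the set in \eqref{fibre} is null.

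\smallskip
{\it Step 3. A net.} The potential $\phi_\eta$ vanishes before the time $s_1$. So the operator $S_0=S^\eta(s_1,s_0)$ does not depend on $\eta$. Divide $[s_0,s_1]$ into $7K$ equal parts. By \eqref{HS}, $S_0$ is a product of $7K$ operators whose squared Hilbert--Schmidt norms are at most $J_0=C(K/\tau)^{n/2}$.

Let $J=\lceil e^2J_0\rceil\le Cm/D$. By the inequality of arithmetic and geometric means, the product of the $J$ largest singular values of each factor is at most $(J_0/J)^{J/2}\le e^{-J}$. This product is the norm of the $J$-th exterior power, so it is submultiplicative. Hence the $J$-th singular value of $S_0$ is at most $e^{-7K}$. Also $\|S_0\|_{L^2\to L^2}\le C$. It follows that $\{S_0f_0:\|f_0\|\le C\}$ has an $e^{-6K}$-net $\mathcal N\subset L^2(G)$, independent of $\eta$, with
\begin{equation}\label{net}
\#\mathcal N\le e^{CKJ}\le e^{CKm/D}.
\end{equation}

Suppose that $Z^\eta$ is $\Lambda$-regular and that $u=S^\eta(\cdot,s_0)f_0$ satisfies \eqref{pat}. Choose $\psi\in\mathcal N$ with $\|u(s_1)-\psi\|\le e^{-6K}$, and put $v^\eta=S^\eta(\cdot,s_1)\psi$. All points and cylinders of the pattern lie after the time $s_1+\eps^2/2$. There, \eqref{HS} and \eqref{room} give $|u-v^\eta|\le e^{-5K}$. Therefore
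\begin{equation}\label{patv}
\begin{gathered}
|v^\eta(X_{i,0})|\ge e^{-9K/8},\qquad|v^\eta(X_{i,N_i})|\le4e^{-2K},\\
e^{-4K}\le|v^\eta(X_{i,k})|\le e^{2K}\quad\text{and}\quad v^\eta/v^\eta(X_{i,k})\ge1/3\ \text{ on }\cC_{i,k}\qquad(0\le k<N_i).
\end{gathered}
\end{equation}
For $\psi\in\mathcal N$, let $E_\psi$ be the closed set of those $\eta$ for which $Z^\eta$ is $\Lambda$-regular and \eqref{patv} holds. Up to a null set, the sets $E_\psi$ cover the set in \eqref{fibre}.

\smallskip
{\it Step 4. The volume of $E_\psi$.} Fix $\psi$, and define the smooth map
\[
\Phi:\R^{\mathcal J}\to\R^{\mathcal J},\qquad\Phi(\eta)=\big(v^\eta(X_{i,k+1})\big)_{(i,k)\in\mathcal J}.
\]
By \eqref{duhamel}, $\Phi(\eta')-\Phi(\eta)=\mathbf A(\eta',\eta)(\eta'-\eta)$ and $\nabla\Phi(\eta)=\mathbf A(\eta,\eta)$, where
\[
\mathbf A(\eta',\eta)_{(i,k),(j,l)}=\int_{\cC_{j,l}}Z^{\eta'}(X_{i,k+1};Y)\,\phi_{j,l}(Y)\,v^\eta(Y)\,dY.
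\]
Group the indices into layers, one for each bundle and each $k$, and order the layers by time. If $(j,l)$ is in a later layer than $(i,k)$, then $\cC_{j,l}$ lies after the time of $X_{i,k+1}$, and the entry is zero. So $\mathbf A$ is block triangular.

Let $\eta,\eta'\in E_\psi$, and consider the diagonal block of one layer. Since $v^\eta$ has constant sign on $\cC_{j,k}$, its entries have the form $b_{ij}\mu_j$. Here $b_{ij}$ is the average of $Z^{\eta'}(X_{i,k+1};\cdot)$ with respect to a probability measure on $\cC_{j,k}$, and
\[
\mu_j=\int\phi_{j,k}v^\eta\,dY,\qquad|\mu_j|\ge\tfrac13\rho^\gamma|v^\eta(X_{j,k})|.
\]
The points $X_{i,k+1}$ and the cylinders $\cC_{j,k}$ lie within parabolic distance $C\eps^2\le C\eps r_k$ of the corresponding points of the original chains. So \eqref{bundle}, (Z3) and (Z1) give, for large $D$,
\[
b_{jj}\ge C^{-1}r_k^{-n},\qquad\sum_{i\ne j}|b_{ij}|\le Cr_k^{-n}\sum_{l\ge1}l^ne^{-l^2D^2/C}\le\tfrac12b_{jj}.
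\]
By Gershgorin's theorem, all eigenvalues of $(b_{ij})$ have modulus at least $1/C$. Multiplying over the layers, we get
\begin{equation}\label{det}
|\det\mathbf A(\eta',\eta)|\ge\prod_{(i,k)\in\mathcal J}\eps^{C}|v^\eta(X_{i,k})|>0,\qquad\eta,\eta'\in E_\psi .
\end{equation}

In particular, $\Phi$ is injective on $E_\psi$. We change variables to $\zeta_{i,k}=v^\eta(X_{i,k})$, $1\le k\le N_i$. By \eqref{det}, \eqref{patv} and \eqref{room},
\begin{equation}\label{vol}
\begin{aligned}
|E_\psi|&\le\prod_{i=1}^m\bigg[\eps^{-CN_i}e^{9K/8}\Big(\int_{e^{-4K}\le|\zeta|\le e^{2K}}\frac{d\zeta}{|\zeta|}\Big)^{N_i-1}\int_{|\zeta|\le4e^{-2K}}d\zeta\bigg]\\
&=\prod_{i=1}^m\Big[8\eps^{-CN_i}(12K)^{N_i-1}e^{-7K/8}\Big]\le e^{-7Km/8+CKm/D}.
\end{aligned}
\end{equation}

\smallskip
{\it Step 5.} Combine \eqref{count}, \eqref{fibre}, \eqref{net} and \eqref{vol}. For given $K$ and $m$, the probability that $Z$ is $\Lambda$-regular and that \eqref{drop} occurs for some admissible system and some $u$ is at most $e^{-7Km/8+CKm/D}$. For large $D$ this is at most $e^{-Km/2}$, which is summable over $K$ and $m$. The Borel--Cantelli lemma provides $K_0$.
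\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S4}

From now on we fix $\omega$ for which Lemma \ref{green}(i) and Theorem \ref{key} hold.

Let $I\times B$ and $\mu$ be as in Definition \ref{pathwise}. It is enough to prove the dichotomy in $B$ for a.e.\ $t\in I$. Indeed, countably many such boxes cover $(0,T)\times G_1$, overlapping balls fall in the same case of the dichotomy, and $G_1$ is connected. We normalize $z$ so that $\|z(s)\|_{L^2(2B)}\le1$ for a.e.\ $s\in I$.

Suppose that the dichotomy fails on a set of times of positive measure. By Fubini's theorem there is $\xi\in\R^n$, $|\xi|\le1$, such that
\[
E=\{(t,x)\in I\times B:\ x+\xi\in B,\ z(t,x)\ne0,\ z(t,x+\xi)=0\}
\]
has positive measure. We shall build a system that contradicts Theorem \ref{key}.

\smallskip
{\it Step 1. A thin level set.} For $K=4^j$, $j\ge1$, the sets
\[
A_K=\{X\in I\times B:\ e^{-3K}<|z(X)|<2e^{-K}\}
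\]
are disjoint. Since $\sum_j1/j=\infty$, there is a subsequence along which $|A_K|\log K\to0$. We let $K\to\infty$ along it. Let $M$ be a positive integer, independent of $K$, to be chosen in Step 3. Put
\[
\eps=\frac1{MK},\qquad N=\Big\lfloor\frac K{D\log(1/\eps)}\Big\rfloor,\qquad P=\Big\lceil\frac1{N\eps}\Big\rceil,\qquad V=\Big(N\eps^2,\frac\xi P\Big).
\]
Then $1\le PN\eps\le2$, $P=O(\log K)$ and $PV\to(0,\xi)$.

By continuity of translations in $L^1$, for large $K$ the set of $X$ with
\[
X,\ X+PV\in I\times B,\qquad|z(X)|\ge2e^{-K},\qquad z(X+PV)=0
\]
has measure at least $|E|/2$. For each such $X$ there is $p\in\{1,\dots,P\}$ with $|z(X+(p-1)V)|\ge2e^{-K}>|z(X+pV)|$. Both points lie in the convex set $I\times B$. One value of $p$ serves for a set of $X$ of measure at least $|E|/(2P)$. Translate this set by $pV$ and remove $A_K$, whose measure is $o(1/P)$. We find that
\[
H=\{X:\ X,\ X-V\in I\times B,\ |z(X-V)|\ge2e^{-K},\ |z(X)|\le e^{-3K}\}
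\]
satisfies $|H|\ge|E|/(4P)$ for large $K$.

\smallskip
{\it Step 2. A short time window.} Put $\tau=\mu/(21K)$ and $u_s=S(\cdot,s)(\mathbf 1_{2B}z(s))$. For large $K$ we have $\tau\ge N\eps^2\ge8\eps^2$. Define
\begin{align*}
\Sigma_s&=\{X\in I\times B:\ s<t<s+3\tau,\ |z(X)-u_s(X)|>e^{-3K}\},\\
H_s&=\{X\in H:\ s+2\tau<t<s+3\tau\}\setminus\big(\Sigma_s\cup(\Sigma_s+V)\big).
\end{align*}
On $\Sigma_s$ the weight in \eqref{local} is at least $e^{7K}$. So Chebyshev's inequality gives $\int_I|\Sigma_s|\,ds=O(e^{-K})$. For large $K$ it follows that
\[
\int_I|H_s|\,ds\ge\tau\big(|H|-3\tau|B|\big)-O(e^{-K})\ge\frac{\tau|E|}{8P}.
\]
Choose $s\in I$ with $\|z(s)\|_{L^2(2B)}\le1$ and $|H_s|\ge\tau|E|/(8PT)$. Then
\begin{equation}\label{fall}
|u_s(X-V)|\ge e^{-K},\qquad|u_s(X)|\le e^{-2K}\qquad\text{for all }X\in H_s.
\end{equation}

\smallskip
{\it Step 3. The system.} By averaging, some translate of the lattice $2N\eps^2\ZZ\times D\eps\ZZ^n$ has $m$ points in $H_s$, where
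\[
m\ge\frac{|H_s|}{2ND^n\eps^{n+2}}\ge\frac{\tau|E|}{32TD^n\eps^{n+1}}=\frac{\mu|E|}{672\,TD^n}M^{n+1}K^n.
\]
On the other hand, $D(K/\tau)^{n/2}=D(21/\mu)^{n/2}K^n$. So we can fix $M$, independently of $K$, such that $m\ge D(K/\tau)^{n/2}$.

For each of these $m$ points $X$, divide the segment from $X-V$ to $X$ into $N$ equal steps. Each step has width $\eps$ and spatial length $|\xi|/(PN)\le\eps$. Segments that end at the same time are $D\eps$-separated, and $d_G\ge D\eps$ on $B$ for large $K$. So these segments form a bundle. Different bundles are separated in time by at least $N\eps^2$. We have thus built an $(\eps,D)$-system in $[s+\tau,T]\times G$ that satisfies \eqref{sizes}. By \eqref{fall}, $u_s$ satisfies \eqref{drop}, which contradicts Theorem \ref{key}.\qed

\section{Proof of Theorem \ref{T2}}\label{S5}

Constants may now depend on $\omega$. We first use one bundle to carry a lower bound from the maximum of a solution to a prescribed set at a later time.

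\begin{lemma}\label{prop}
There is a constant $C_1$ with the following property. Let $z=S(\cdot,s)f$ with $\|f\|\le1$. Let $\tau>0$ and $s+\tau\le t_-<t_+\le T$. Let $r\le d_G(x_0)/2$, and let $E\subset B(x_0,r)$ be measurable. Let $K\ge C_1$ be an integer and put $L=\log(K/r)$. Suppose that some $M\ge1$ satisfies
\begin{equation}\label{cond}
M^n|E|\ge C_1r^n\Big(\frac K\tau\Big)^{n/2},\qquad t_+-t_-\ge\frac{C_1}M,\qquad ML+M^2(t_+-t_-)\le\frac K{C_1L}.
\end{equation}
Then $\max_G|z(t_-)|\ge e^{-K}$ implies $\sup_E|z(t_+)|\ge e^{-4K}$.
\end{lemma}

\begin{proof}
Here $C$ denotes constants independent of $C_1$. For large $C_1$, \eqref{cond} gives $K/\tau\le M^2\le K^2$. Hence $\tau\ge1/K$ and $t_+-t_-\ge1/K$. In view of \eqref{HS}, Lemma \ref{select} applies with $\eps=1/K$ at a maximum point of $|z(t_-)|$. It gives a time $t_0\in[t_--K^{-6},t_-]$ and a ball $B(y,\rho)$, $\rho=K^{-n-6}$, on which $|z(t_0)|\ge e^{-2K}$. Since $z$ vanishes outside $G$, we have $d_G(y)\ge\rho$.

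There is a Lipschitz path $(\xi,\lambda)$ of centers and radii from $(y,\rho/2)$ to $(x_0,r)$ along which $\rho r/C\le\lambda\le d_G(\xi)/2$, and such that
\[
\max\lambda\ge\frac1C,\qquad\int(|\dot\xi|+|\dot\lambda|)\le C,\qquad\int\frac{|\dot\xi|+|\dot\lambda|}\lambda\le CL .
\]
To see this, use the uniform cone condition. There is $c\in(0,1/4)$ such that each $x\in G$ has a unit vector $\nu$ with $d_G(x+\sigma\nu)\ge c\sigma$ for $0\le\sigma\le c$. Starting from either end $(x,\lambda')$, shrink the radius to $c\lambda'/4$, and then follow $(x+\sigma\nu,c(\lambda'+\sigma)/4)$. Join the two resulting points inside a fixed compact subset of $G$.

Cut the path into pieces on which the last integral equals $1/(2DM)$, except that the final piece may be shorter. Let $(\xi_k,\lambda_k)$ be the division points, and put $r_k=\lambda_k/(DM)$. On each piece $\lambda$ varies by a factor at most $2$. So the $k$-th piece has length at most $r_k$ and, except for the final piece, at least $r_k/4$. There are at most $CML$ pieces, and $\sum_kr_k^2\le C/M$.

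Give the $k$-th step the duration $r_k^2$. For large $C_1$, at least $1/M$ of the time $t_+-t_0$ is left over. We spend it at rest at a division point with $\lambda_k\ge1/C$, in equal steps of width between $r_k/2$ and $r_k$. After renumbering, the total number of steps is
\[
N\le C\big(ML+M^2(t_+-t_-)\big)\le\frac{CK}{C_1L}.
\]

Let $\ell=1/\lfloor M/r\rfloor\in[r/M,2r/M]$. Some translate of $\ell\ZZ^n$ has $m\ge|E|\ell^{-n}$ points in $E$. Write them as $x_0+rv_i$, so that $|v_i|\le1$ and $|v_i-v_j|\ge1/M$. The chains $x_{i,k}=\xi_k+\lambda_kv_i$ satisfy \eqref{bundle} with $\eps=\ell K^{-n-7}$, because all widths are at least $\rho r/(CM)\ge\eps$. Their end points lie in a translate of $\{0\}\times\eps\ZZ^n$, and $\log(1/\eps)\le CL$.

For large $C_1$, Theorem \ref{key} therefore applies with $2K$ and $\tau/2$ in place of $K$ and $\tau$. Since $|z|\ge e^{-2K}$ at all initial points, $|z|>e^{-4K}$ at some end point.
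\end{proof}

We now prove Theorem \ref{T2}. We may assume that $\|f\|=1$.

\smallskip
{\it Step 1. Backward uniqueness.} By Lemma \ref{green}(i), there is $\tau\in(0,T-s)$ with $z(s+\tau)\ne0$. Fix a ball $E=B(x_0,r)$ with $r\le d_G(x_0)/2$, and take $M$ to be a large multiple of $\sqrt K$. Lemma \ref{prop} gives a constant $C$, depending on $\tau$, such that for all large $K$ and $s+\tau\le t_-<t_+\le T$,
\[
\max_G|z(t_-)|\ge e^{-K}\quad\text{and}\quad\frac C{\sqrt K}\le t_+-t_-\le\frac1{C\log K}\quad\Longrightarrow\quad\max_G|z(t_+)|\ge e^{-4K}.
\]
Put $K_j=4^jK$ for $j\ge0$. Take $K$ so large that $\max_G|z(s+\tau)|\ge e^{-K}$, the intervals $[C/\sqrt{K_j},1/(C\log K_j)]$ are nonempty, and $\sum_jC/\sqrt{K_j}\le T-s-\tau$. Since $\sum_j1/\log K_j=\infty$, we can write $T-s-\tau=\Delta_0+\dots+\Delta_J$ with $\Delta_j$ in the $j$-th interval. Applying the implication $J+1$ times gives $z(T)\ne0$. Hence $z(t)\ne0$ for all $t\in(s,T]$.

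\smallskip
{\it Step 2. Proof of \eqref{interp} and of {\rm(i)}.} Replacing $E$ by a subset of positive measure, we may assume that $E\subset B(x_0,r)$ with $r\le d_G(x_0)/2$. In this step constants depend on $E$, but not on $s,t,f$. Put $\tau=(t-s)/2$ and
\[
E'=\big\{x\in E:\ |z(t,x)|\le2|E|^{-1}\|z(t)\|_{L^1(E)}\big\},
\]
so that $|E'|\ge|E|/2$. Take $M=C_2\sqrt{K/\tau}$, with $C_2$ so large that the first condition in \eqref{cond} holds for $E'$. Take $t_+=t$ and $t_-=t-C_1/M$. If $K\ge C_3\tau^{-2}$ with $C_3$ large, then $t_-\ge s+\tau$ and $M\le C_2K^{3/4}$, so all the hypotheses of Lemma \ref{prop} hold.

By (Z1), $\max_G|z(t_-)|\ge\|z(t)\|/C_4$. Let $K$ be the least integer such that $K\ge C_3\tau^{-2}$ and $e^{-K}\le\|z(t)\|/C_4$. Since $\|z(t)\|\le C$ and $\tau\le T$, we have $e^{-K}\ge e^{-C/\tau^2}\|z(t)\|$. Lemma \ref{prop} now gives
\[
2|E|^{-1}\|z(t)\|_{L^1(E)}\ge\sup_{E'}|z(t)|\ge e^{-4K}\ge e^{-4C/\tau^2}\|z(t)\|^4.
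\]
This is \eqref{interp}. Together with Step 1, it proves (i).

\smallskip
{\it Step 3. Proof of \eqref{obs}.} Let $\theta\in(0,1)$, $t_j=\theta^jT$ and $\delta_j=t_j-t_{j+1}$. For $t\in(t_j-\delta_j/2,t_j)$, apply \eqref{interp} between the times $t_{j+1}$ and $t$. With Young's inequality, this gives
\[
\|z(t_j)\|\le C\|z(t)\|\le e^{-1/\delta_j^2}\|z(t_{j+1})\|+e^{C/\delta_j^2}\|z(t)\|_{L^1(E)}.
\]
Averaging in $t$, we find $A>0$, independent of $j$ and $\theta$, such that
\[
e^{-A/\delta_j^2}\|z(t_j)\|-e^{-(A+1)/\delta_j^2}\|z(t_{j+1})\|\le\int_{t_{j+1}}^{t_j}\|z(t)\|_{L^1(E)}\,dt.
\]
Choose $\theta^2=A/(A+1)$, so that $(A+1)/\delta_j^2=A/\delta_{j+1}^2$. The sum over $j\ge0$ telescopes and gives \eqref{obs}.

\smallskip
{\it Step 4. Proof of {\rm(iii)}.} Fix $\tau=(t-s)/2$, and let $E=B(x_0,r)$ with $r$ small. Take $M=C_5\sqrt K$, where $C_5$ is independent of $r$ and so large that the first condition in \eqref{cond} holds. Put $t_+=t$, $t_-=t-C_1/M$ and $K=\lceil C_6|\log r|^4\rceil$. For small $r$ we have $C_1\le L\le2|\log r|$. Hence
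\[
C_1L(ML+C_1M)\le8C_1C_5\sqrt K\,|\log r|^2\le K,
\]
provided that $C_6\ge(8C_1C_5)^2$. So \eqref{cond} holds. By Step 1, for small $r$ we also have $t_-\ge s+\tau$ and $\max_G|z(t_-)|\ge\|z(t)\|/C_4\ge e^{-K}$. Lemma \ref{prop} gives $\sup_{B(x_0,r)}|z(t)|\ge e^{-4K}$, which is (iii).\qed

\end{document}
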